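\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\K{\mathcal{K}}
\def\D{\mathcal{D}}
\def\W{\mathcal{W}}
\def\Er{\mathcal{E}}
\def\A{\mathsf{A}}
\def\sft{\mathsf{t}}
\def\e{\mathbf{e}}
\def\ve{\varepsilon}
\def\Tr{\operatorname{Tr}}
\def\im{\operatorname{Im}}
\def\spec{\operatorname{spec}}
\def\ii{\mathrm{i}}
\def\av#1{\langle #1\rangle}

\begin{document}

\title{\Large Edge Universality for Sparse MANOVA Matrices\\ and Random Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the weighted adjacency matrix of a random $N$-fold lift of a fixed finite graph. A biregular base graph gives a MANOVA matrix that has the limiting density of the Jacobi ensemble but only boundedly many nonzero entries per row. For every connected base graph with more edges than vertices, we show that the extreme new eigenvalues converge on the scale $N^{-2/3}$ to the Airy$_1$ point process. The same holds at every regular inner edge of the spectrum. In particular, both extreme roots of the sparse MANOVA matrix have Tracy-Widom fluctuations. Moreover, a random lift is Ramanujan with limiting probability about $0.83$ if the base graph is bipartite and about $0.69$ otherwise. Every such graph therefore has two-sided Ramanujan lifts of all large degrees.
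\end{abstract}

{\bf AMS Subject Classification:} 60B20, 15B52, 05C80, 62H10

\medskip
{\bf Keywords:} MANOVA random matrix, Random lift, Tracy-Widom law, Ramanujan graph.

\section{Introduction}

Among the three classical ensembles, the Jacobi ensemble is the one that comes from multivariate analysis of variance. It describes the eigenvalues of
\begin{equation}\label{manova}
(XX^*+YY^*)^{-1/2}\,YY^*\,(XX^*+YY^*)^{-1/2}
\end{equation}
for Gaussian matrices $X$ and $Y$ of sizes $n\times bn$ and $n\times an$. Their empirical distribution converges to Wachter's law \cite{Wac}, supported between
$$
\lambda_\pm=\Big(\sqrt{\tfrac{a}{a+b}\big(1-\tfrac1{a+b}\big)}\pm\sqrt{\tfrac1{a+b}\big(1-\tfrac a{a+b}\big)}\Big)^2,
$$
and the largest one has Tracy-Widom fluctuations \cite{Joh}. Erd\H os and Farrell \cite{EF} proved a local version of Wachter's law for independent non-Gaussian entries, as a step towards universality. For independent entries the Tracy-Widom law was later obtained in \cite{HPZ}.

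Wachter's law also arises from data with far less randomness. Suppose that the response is categorical, that each of $n$ categories is observed $d_1$ times, and that the observations are divided into groups of size $d_2$, where $d_1>d_2\ge2$. Let $A$ count the observations of each category in each group. With indicator coding, the sums of squares are $YY^*=AA^*/d_2$ and $XX^*+YY^*=d_1I$. So \eqref{manova} becomes the \emph{sparse MANOVA matrix} $AA^*/(d_1d_2)$, with $a=d_1/d_2$, $a+b=d_1$ and
\begin{equation}\label{lpm}
\lambda_\pm=\frac{(\sqrt{d_1-1}\pm\sqrt{d_2-1})^2}{d_1d_2}.
\end{equation}
Here $A$ is the incidence matrix of a biregular bipartite graph. If a fixed design is replicated $N$ times and each observation is reassigned among the replicates by a random permutation, this graph is a random lift.

Random lifts of general graphs have been studied for their expansion. Friedman \cite{Fri} conjectured that their new eigenvalues asymptotically stay within the spectral radius of the universal cover. Bordenave and Collins \cite{BC} proved this, and a polynomial rate follows from the method of \cite{CGTV}. Biregular graphs were treated in \cite{BDH}. A lift is called \emph{Ramanujan} if the bound holds with no error. Interlacing polynomials produce lifts that satisfy it on one side of the spectrum, and hence Ramanujan lifts of bipartite graphs \cite{MSS,HPS}; these works leave the two-sided problem open. The fluctuations were identified for uniformly random regular graphs by Huang, McKenzie and Yau \cite{HMY}, building on the local laws of \cite{BHY,HY}. Bourgade and Huang \cite{BH} simplified that proof by showing that the Airy processes are characterized by loop equations. Their criterion has since been used in the bulk, for regular graphs \cite{HHW} and for polynomials in Wigner matrices \cite{GHW}.

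In this paper we prove edge universality for random lifts of an arbitrary weighted graph with more edges than vertices. To our knowledge, no limit law was known for irregular base graphs, including the biregular ones that give \eqref{lpm}, and the existence of two-sided Ramanujan lifts of a general graph was open. We do not use the local laws of \cite{BHY,HY}, which concern regular graphs. The estimates we need are proved directly, and they are short because the density of states is small near an edge.

\section{Statement of the Main Result}

Let $\B$ be a finite connected graph with more edges than vertices. Loops and multiple edges are allowed. Each edge gives two directed edges $e$ and $\bar e$. We write $e_-$ for the tail, $e_+$ for the head, and $e\to f$ if $f_-=e_+$ and $f\ne\bar e$. Fix real weights $a_e=a_{\bar e}\neq0$ and $b_v$.

A \emph{random $N$-lift} $\G$ is given by uniform permutations $\sigma_e=\sigma_{\bar e}^{-1}$ of $\{1,\dots,N\}$, independent for different edges of $\B$. Its vertices are the pairs $(v,k)$, and it has a directed edge of \emph{type} $e$ from $(e_-,k)$ to $(e_+,\sigma_ek)$. Any quantity indexed by $\B$ is extended to the vertices $x$ and directed edges $i$ of a cover through their types. We set
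$$
H=\sum_xb_x\,\e_x\e_x^T+\sum_ia_i\,\e_{i_-}\e_{i_+}^T ,
$$
where $\e_x$ is a coordinate vector. Let $\Pi$ project onto the orthogonal complement of the vectors that are constant on fibers. It commutes with $H$, and the eigenvalues of $H$ on its range are the \emph{new eigenvalues}.

Let $H_T$ be the same operator on the universal covering tree $T$, and let $G_T=(z-H_T)^{-1}$. We write $M_v(z)$ for the diagonal entries of $G_T$. We write $\Sigma_e(z)/a_e^2$ for the diagonal entry, at the head of an edge of type $e$, of the resolvent of the subtree beyond that edge. Set
$$
m_0=\sum_vM_v,\qquad \zeta_e=\Sigma_e/a_e .
$$

\begin{definition}
Let $E\in\spec H_T$ be the left endpoint of a gap in the spectrum, possibly the unbounded gap. We call $E$ a \emph{regular right edge} if all $\Sigma_e$ and $M_v$ are analytic functions of $\sqrt{z-E}$ near $E$ that do not vanish at $E$, and
$$
m_0(z)=m_0(E)-\gamma\sqrt{z-E}+O(|z-E|),\qquad\gamma>0.
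$$
Regular left edges are defined by passing to $-H$. Two regular edges $E,E'$ are \emph{unrelated} if $1$ is not an eigenvalue of the matrix $\big(\zeta_e(E)\zeta_e(E')1_{e\to f}\big)_{e,f}$.
\end{definition}

The Airy$_1$ point process is the edge limit of the GOE. The distribution function $F_1$ of its largest point is the Tracy-Widom law, and $F_1(0)=0.83\ldots$

\begin{theorem}\label{main}
$i)$ The largest and the smallest point of $\spec H_T$ are regular edges.

\noindent $ii)$ Let $E$ be a regular right edge and let $\kappa_0>0$ be small. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the new eigenvalues of $H$ below $E+\kappa_0$. Then for every $k$,
$$
\big((\gamma N)^{2/3}(\lambda_j-E)\big)_{j\le k}
$$
converges in distribution to the $k$ largest points of the Airy$_1$ process. If $E=\max\spec H_T$, then with probability tending to one no new eigenvalue exceeds $E+\kappa_0$. The reflected statements hold at left edges.

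\noindent $iii)$ The limits at finitely many pairwise unrelated regular edges are independent.
\end{theorem}

\begin{corollary}\label{ram}
Let $H$ be the adjacency matrix. The probability that all new eigenvalues lie in $[-\|H_T\|,\|H_T\|]$ tends to $F_1(0)$ if $\B$ is bipartite, and to $F_1(0)^2=0.69\ldots$ otherwise. In particular, $\B$ has a Ramanujan $N$-lift for every large $N$.
\end{corollary}

\begin{corollary}\label{sparse}
Let $\B$ be bipartite and $(d_1,d_2)$-biregular with $d_1>d_2\ge2$. Let $\lambda_{\max}$ and $\lambda_{\min}$ be the extreme new eigenvalues of the sparse MANOVA matrix of a random lift. There are constants $c_\pm>0$ such that
$$
c_+N^{2/3}(\lambda_{\max}-\lambda_+)\qquad\text{and}\qquad c_-N^{2/3}(\lambda_--\lambda_{\min})
$$
both converge in distribution to $F_1$. The limits are independent if $\B$ has a cycle of length $2$ modulo $4$.
\end{corollary}

We make no claim about inner edges that are not regular. Two results are taken from the literature.

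\begin{theorem}[\cite{BC}]\label{BC}
Consider a self-adjoint polynomial with matrix coefficients in independent uniform permutation matrices and their adjoints, restricted to the complement of the constant vectors. With probability tending to one, its spectrum lies within any fixed distance of the spectrum of the same polynomial in the generators of the free group, acting in the regular representation.
\end{theorem}

For a holomorphic function $s$ we set
$$
\Xi(w,w')=\partial_{w'}\frac{s(w)-s(w')}{w-w'} .
$$

\begin{theorem}[{\cite[Section 1.1]{BH}, $\beta=1$}]\label{BH}
Let $s$ be a random Nevanlinna function, extended by $s(\bar w)=\overline{s(w)}$, whose representing measure is a locally finite sum of unit masses. Assume that every $s(w)$ has all moments, and that for all $k\ge0$ and all nonreal $w,w_1,\dots,w_k$,
$$
\E\Big[\big(s(w)^2-w+s'(w)\big)\prod_{j}s(w_j)+2\sum_j\Xi(w,w_j)\prod_{l\ne j}s(w_l)\Big]=0 .
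$$
Then the poles of $s$ form the Airy$_1$ point process.
\end{theorem}

\subsection{General Approach}

We first condition on the girth being larger than a big constant. At the end we put the short cycles back and show that they do not move the eigenvalues near the edge.

Under this conditioning we resample the boundary edges of a ball, as in \cite{BHY,HY}. For us a ball of bounded radius suffices. It gives a uniform bound on the rows of the resolvent, and near an edge this bound alone keeps every entry of the resolvent close to its value on the tree. The same resampling bounds the mean square of the local errors.

An exact identity then expresses the Stieltjes transform through one observable on the edges of the lift, which we evaluate by a single switching. This gives first a stable quadratic equation and then the loop equations. The initial estimate uses the polynomial method of \cite{CGTV}. Moments are extracted from the loop equations as in \cite{BMP}.

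\subsection{Conventions}

We fix a regular right edge $E$ and a small $\kappa_0>0$, and write
$$
z=E+\kappa+\ii\eta,\qquad t=|z-E|^{1/2},\qquad \Psi=|\eta|^{1/2}.
$$
Statements for $\eta<0$ follow by conjugation. We set $L=z-H$ and
$$
G=\Pi L^{-1},\qquad m=\frac1N\Tr G,\qquad\Delta=m-m_0,\qquad \W(z)=\max_x\|G\e_x\|^2 .
$$
Note that $G$ is symmetric, $GL=\Pi=I+O(1/N)$ entrywise, and $|\im G_{xx}|=|\eta|\,\|G\e_x\|^2$.

The constants $C,c$ depend only on the weighted graph $\B$ and on $\kappa_0$, and $C_\ell$ may also depend on $\ell$. Constants in $O(\cdot)$ may depend on all fixed parameters. We fix a small $\delta>0$ and write $X\preceq Y$ if $|X|\le N^{C\delta}Y$ for large $N$.

Let $\P_R$ be the law of $\G$ conditioned to have girth larger than $R$. An event holds \emph{with overwhelming probability} (w.o.p.) if for every $D$, every sufficiently large fixed $R$ and all large $N$, its complement has $\P_R$-probability at most $N^{-D}$. All quantities below are polynomially bounded and have polynomial Lipschitz constants in $z$. So we pass from a grid to all $z$ without comment, and exceptional events contribute $O(N^{-D})$ to expectations.

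\section{Lifts of Large Girth}

In this section $\E$ is the expectation under $\P_R$. For a parameter $\epsilon>0$ we set
$$
\D=\big\{z:\ 0\le\kappa\le\kappa_0,\ \ (\gamma N)^{-2/3}\le\eta\le\kappa_0,\ \ |z-E|\ge N^{-2/3+\epsilon}\big\}.
$$

\begin{theorem}\label{local}
There is a constant $C_1$ such that the following holds for all small $\delta$ and $\epsilon=C_1\delta$. W.o.p., for all $z\in\D$,
$$
|m(z)-m_0(z)|\le N^{-\delta/2}\sqrt\eta,\qquad \W(z)\le C\eta^{-1/2-\delta}.
$$
\end{theorem}

On the microscopic scale we put $z=E+(\gamma N)^{-2/3}w$ and
$$
s(w)=s_E(w)=-\gamma^{-2/3}N^{1/3}\big(m(z)-m_0(E)\big)=\sum_j\frac1{x_j-w}+\text{const},
$$
where $x_j$ are the rescaled new eigenvalues and the constant is real. Thus $\Xi(w,w')=\sum_j(x_j-w)^{-1}(x_j-w')^{-2}$. We call $w$, and the corresponding $z$, \emph{microscopic} if $|w|\le N^{2\epsilon}$ and $|\im w|$ is at least some fixed positive constant.

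\begin{theorem}\label{loop}
Let each of $E_1,\dots,E_k$ be a regular edge that is equal or unrelated to $E$. Let $w,w_1,\dots,w_k$ be microscopic and set $s_j=s_{E_j}(w_j)$. Let $F=F(s_1,\dots,s_k)$ be smooth, with derivatives of order at most two, including $F$ itself, that are $O\big((1+|w|+\sum|s_j|)^p\big)$. If $\delta$ is small and $R$ is large, depending on $p$, then
$$
\E\Big[\big(s(w)^2-w+s'(w)\big)F+2\!\!\sum_{j:E_j=E}\!\!\big(\Xi(w,w_j)\partial_jF+\Xi(w,\bar w_j)\bar\partial_jF\big)\Big]=O(N^{-1/50}).
$$
\end{theorem}

\subsection{The Green Function of the Tree}

Set $r_e=\zeta_e\zeta_{\bar e}$, $\nu_e=1/(a_e(1-r_e))$ and $B(z)=(\zeta_e^21_{e\to f})_{e,f}$. To a directed edge $i$ of a cover of $\B$ we attach the vector
$$
q_i=a_i\,(\e_{i_+}-\zeta_i\,\e_{i_-}).
$$
The following facts are proved in Appendix \ref{app}.

\begin{lemma}\label{tree}
For $|z-E|\le2\kappa_0$ the functions $M_v,\zeta_e,\nu_e$ are bounded, and the following hold.
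\begin{enumerate}
\item The matrix $B(E)$ has the simple eigenvalue $1$. Its eigenvector $\pi$ can be normalized by $\sum_fM_{f_-}(E)^2\pi_f=1$.
\item For some $\vartheta<1$ we have $\sum_{e_1\to\dots\to e_\ell}|\zeta_{e_1}\cdots\zeta_{e_\ell}|^4\le C\vartheta^\ell$.
\item $G_T(x,y)$ is $M_x$ times the product of the $\zeta_i$ along the path from $x$ to $y$. The vector $G_Tq_i$ is supported on the subtree beyond $i$, and it depends only on this subtree and the type of $i$.
\item On every cover,
\begin{equation}\label{rec}
q_i=\zeta_i\Big(L\e_{i_+}+\sum_{i\to j}q_j\Big),\qquad \e_x=M_x\Big(L\e_x+\sum_{j_-=x}q_j\Big).
\end{equation}
\item There are numbers $\omega_e$ and a diagonal matrix $\Lambda$ that is constant on fibers, both analytic in $\sqrt{z-E}$, such that on every cover
\begin{equation}\label{ident}
\sqrt{z-E}\;I+\Lambda L+L\Lambda=\sum_i\omega_i\,q_iq_{\bar i}^T .
\end{equation}
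At $z=E$ we have $2\gamma\sum_e\omega_e\nu_e\pi_e\pi_{\bar e}=1$.
\end{enumerate}
\end{lemma}

Let the ball $B_{\ell+1}(o)$ be a tree. The \emph{boundary edges} of $B_\ell(o)$ are the directed edges that lead from distance $\ell$ to distance $\ell+1$. Iterating \eqref{rec} shows that every vector supported on $B_{\ell+1}(o)$ can be written as
\begin{equation}\label{expand}
L\phi+\sum_{i\text{ boundary}}c_i\,q_i,\qquad\phi\text{ supported on }B_\ell(o).
\end{equation}
For a bounded vector, $\phi$ and the $c_i$ are bounded by $C_\ell$. For $\e_o$, and for $q_j$ with $j_-=o$, we have $\sum_i|c_i|^4\le C\vartheta^\ell$.

Let $S$ be a union of disjoint subtrees of $\G$, and let $\T$ be the forest with one copy of $T$ for each of them. We define the \emph{local error}
$$
\Er=(G-G_\T)|_S,\qquad \ve_{ij}=q_i^T\Er q_j .
$$
If $S$ contains $x$ and its neighbors, then $\Er L\e_x=O(1/N)$. We set
$$
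\rho_e=\frac1N\sum_{i\text{ of type }e}\ve_{ii},\qquad \xi_e=\frac1N\sum_{i\text{ of type }e}\ve_{i\bar i},\qquad\Theta=|\Delta|+\max_e|\rho_e| .
$$
Multiply \eqref{ident} by $G$, take the trace, and subtract the same identity on the tree, summed over one vertex of each type. This gives
\begin{equation}\label{exact}
\sqrt{z-E}\;\Delta=\sum_e\omega_e\xi_e+O(1/N).
\end{equation}

\subsection{Switchings}

Fix a root $o$, a radius $\ell$ with $R\ge8(\ell+2)$, and a set of boundary edges of $B_\ell(o)$. For each edge $i$ in this set, choose an edge $i'$ of the same type by choosing its tail uniformly and independently. Then exchange the heads of $i$ and $i'$. Edges keep their names according to their tails and types.

The switching is \emph{admissible} if the old and the new lift both have girth larger than $R$, and in each of them the edges $i'$ are at distance more than $R/2$ from each other and from $B_{\ell+1}(o)$. We denote the new lift by $\tilde\G$, and put $\tilde\G=\G$ if the switching is not admissible. Quantities in $\tilde\G$ carry a tilde. For fixed tails the map $\G\mapsto\tilde\G$ is an involution, so it preserves $\P_R$.

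Given $\G$, the switching is admissible with probability $1-O(1/N)$. Indeed, it is enough that these distances exceed $2R$ in $\G$. After the chosen edges are removed, an endpoint of $i'$ is then at distance at least $R$ from all other endpoints, and the heads of two boundary edges are at distance at least $R-2\ell-2$.

Let $S$ consist of $B_{\ell+1}(o)$ and the edges $i'$, and write $\tilde L=L+V$. Applying the same switching to $\T$ gives a forest $\tilde\T$ of copies of $T$. On $\C^S$ we define the matrices
$$
\A=(1+VG_\T)^{-1}=1-VG_{\tilde\T}=L_\T G_{\tilde\T},\qquad\sft=\A V,
$$
which are bounded by $C_\ell$. A \emph{single switching} is one with $\ell=0$ and one edge $i$.

\begin{lemma}\label{pert}
Suppose that $\|\sft\Er\|\le1/2$. Then for $y\in\C^S$,
\begin{gather}
\tilde Gy=G(1+\sft\Er)^{-1}\A y,\qquad\tilde G=G-G(1+\sft\Er)^{-1}\sft\,G,\label{Gt}\\
\tilde\Er=\A^T\Er(1+\sft\Er)^{-1}\A .\label{Et}
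\end{gather}
Moreover $\A\tilde q_i=q_{i'}$ and $\A\tilde q_{i'}=q_i$. For a single switching we also have $\A\tilde q_j=q_j$ when $j$ is $\bar i$, $\bar i'$ or another edge leaving $o$, and
\begin{equation}\label{tform}
\sft=\nu_i\,(uv^T+vu^T),\qquad u=q_i-q_{i'},\quad v=q_{\bar i}-q_{\bar i'}.
\end{equation}
\end{lemma}

\begin{proof}
Both lifts act in the same way on vectors that are constant on fibers, so $V=\Pi V\Pi$ and $\tilde G(1+VG)=G$. On $\C^S$ we have $1+VG=\A^{-1}(1+\sft\Er)$, which gives \eqref{Gt}. Subtracting $G_{\tilde\T}=G_\T\A$ and using $1-G_\T\sft=\A^T$ gives \eqref{Et}.

The subtree beyond $i$ in $\tilde\T$ is the subtree beyond $i'$ in $\T$. By Lemma \ref{tree}, $G_{\tilde\T}\tilde q_i=G_\T q_{i'}$, that is, $\A\tilde q_i=q_{i'}$. The other cases are the same.

For a single switching let $\alpha=\e_{i_-}-\e_{i'_-}$ and $\beta=\e_{i_+}-\e_{i'_+}$, with the heads taken in $\G$. Then $u=a_i(\beta-\zeta_i\alpha)$, $v=a_i(\alpha-\zeta_{\bar i}\beta)$, and
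$$
V=a_i(\alpha\beta^T+\beta\alpha^T)=\nu_i\big[a_i(\beta+\zeta_i\alpha)v^T+a_i(\alpha+\zeta_{\bar i}\beta)u^T\big].
$$
Here $a_i(\beta+\zeta_i\alpha)=\tilde q_{i'}-\tilde q_i$ and $a_i(\alpha+\zeta_{\bar i}\beta)=\tilde q_{\bar i}-\tilde q_{\bar i'}$. Applying $\A$ gives \eqref{tform}.
\end{proof}

In particular, with $g_x=\max_{y\in S}|G_{xy}|$,
\begin{equation}\label{incr}
|\tilde G_{xy}-G_{xy}|\le C_\ell\, g_xg_y,\qquad\sum_xg_x^2\le C_\ell\W .
\end{equation}

We now explain why a bound on $\W$ makes $\Er$ small. Let $z^\theta=E+\max(\kappa,0)+\ii\theta$. Suppose that $\kappa\ge0$ and $\W(z^{\eta'})\le C\eta'^{-1/2-\delta}$ for $\eta\le\eta'\le\theta$. Since $|\partial_zG_{xy}|\le\W$, integration gives
\begin{equation}\label{close}
\max_{x,y}|G(z)_{xy}-G(z^\theta)_{xy}|\le C\theta^{1/2-\delta}\le C\theta^{1/4}.
\end{equation}
For fixed $\theta$, the resolvent at $z^\theta$ is approximated in norm by polynomials of degree at most $R/5$, with an error that tends to zero as $R\to\infty$. Such polynomials have the same entries on $S$ in $\G$ and in $\T$. The entries of $G_\T$ on $S$ change by at most $C_\ell\sqrt\theta$ between $z$ and $z^\theta$. Hence, if $R$ is large depending on $\theta$ and $\ell$, then \eqref{close} implies
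\begin{equation}\label{small}
\|\Er\|\le C_\ell\,\theta^{1/4}\qquad\text{for every admissible switching.}
\end{equation}

\subsection{Short Cycles and an Initial Estimate}

A cycle is \emph{short} if its length is at most $R$. Let $\K$ be a union of disjoint short cycles that can occur in a lift. To \emph{plant} $\K$ in a lift, we go through the edges of $\K$. For an edge of type $e$ from $x$ to $y$, we exchange the heads of the edge of type $e$ leaving $x$ and the edge of type $e$ entering $y$. The next lemma is a standard switching argument.

\begin{lemma}\label{plant}
For fixed $R$, the probability of girth larger than $R$ is bounded below as $N\to\infty$. There is a coupling of $\G\sim\P$, $\G_0\sim\P_R$ and a random $\K$ of tight size such that, with probability $1-o(1)$, the lift $\G$ is obtained by planting $\K$ in $\G_0$. For any fixed radius, the balls of $\G_0$ around the vertices of $\K$ are disjoint trees with probability $1-o(1)$.
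\end{lemma}

\begin{proof}
By first moments, the number of short cycles is tight and they are disjoint with probability $1-o(1)$. Fix $\K$ of bounded size. Planting $\K$ in a uniform lift gives a uniform lift among those containing $\K$, as one checks edge by edge.

With probability $1-o(1)$, the balls of any fixed radius around the vertices of $\K$ are disjoint trees before planting. In that case planting adds the cycles of $\K$ and neither creates nor destroys any other short cycle. Hence
$$
\P(\text{the short cycles are exactly }\K)=\P(\K\subset\G)\big(\P(\text{girth}>R)+o(1)\big).
$$
The sum of $\P(\K\subset\G)$ over all $\K$ with at most $k$ cycles is bounded, while the left sides add up to at least $1/2$ if $k$ is large. This proves the first claim. Conditioning the original lift on its girth now gives the coupling, with $\K$ independent of $\G_0$.
\end{proof}

\begin{lemma}\label{init}
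For $0\le\kappa\le\kappa_0$ and $N^{-1/30}\le\eta\le\kappa_0$, w.o.p.
$$
\frac1N\sum_x|\Er_{xx}|+\frac1N\sum_i|\Er_{i_-i_+}|\le N^{-1/3}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{plant} we may work without conditioning. Let $f$ be a polynomial of degree $n$, with supremum $\|f\|$ on a fixed interval containing all spectra. Let $y=x$, or let $y$ be the neighbor of $x$ along a given type. We consider the mean square of the difference between $f(H)_{xy}$ and its value on the tree.

This mean square is a linear combination of probabilities that two closed walks of length at most $n+1$ in $\B$ both lift to closed walks at $x$. We sum over the shape of the subgraph traced by the two walks. A shape with $k_v$ vertices over $v$ and $n_e$ edges over the undirected edge $e$ has probability $N^{-1}\prod_v(N)_{k_v}/\prod_e(N)_{n_e}$, where $(N)_k$ is a falling factorial. So for $N\ge Cn^2$ the mean square equals $P(1/N)/Q(1/N)$. Here $P$ is a polynomial of degree at most $Cn$, and $Q(\tau)$ is a fixed power of $\prod_{j\le2n+2}(1-j\tau)$, so that $1/2\le Q(1/N)\le1$.

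We have $P(0)=0$ by local convergence, and $|P(1/N)|\le4\|f\|^2$. Let $n_0=Cn^2$ with $C$ large. Every point of $[0,1/n_0]$ is within $n_0^{-2}$ of some $1/N$ with $N\ge n_0$. Markov's inequality $\|P'\|\le2n_0(\deg P)^2\|P\|$ on this interval therefore gives first $\|P\|\le8\|f\|^2$ and then $|P(1/N)|\le Cn^4\|f\|^2/N$.

The function $(z-\cdot)^{-1}$ is approximated within $1/N$ by a polynomial of degree $C\eta^{-1}\log N$. The projection $\Pi$ changes an entry by $O(1/(N\eta))$. So the sum in the lemma has expectation $O(N^{-3/8})$. A transposition in one permutation changes $G$ by at most $C/\eta$ in trace norm, and so changes the sum by at most $C/(N\eta)$. Azuma's inequality for random permutations completes the proof.
\end{proof}

\subsection{A Bound on the Rows of $G$}

\begin{lemma}\label{rows}
Fix $\kappa\in[0,\kappa_0]$, $\eta_*\ge1/N$ and a constant $c_1>0$. Suppose that for each $\eta\in[\eta_*,\kappa_0]$, w.o.p. all but $N^{1-c_1}$ vertices satisfy
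\begin{equation}\label{typ}
\|G\e_x\|^2\le C\eta^{-1/2-\delta/2}.
\end{equation}
Then w.o.p. $\W(z)\le C\eta^{-1/2-\delta}$ for all $\eta\in[\eta_*,\kappa_0]$.
\end{lemma}

\begin{proof}
Given $D$, we choose $k$ with $c_1k>D+2$, then $\ell$ large, then $\eta_0$ small, and finally $R$ large. Let $\Gamma(\eta)=\eta^{-1/4-\delta/2}$. For $\eta\ge\eta_0$, polynomial approximation and $|\im M_x|\le C\sqrt\eta$ give $\W\le C\eta^{-1/2}$ deterministically. In particular $\W^{1/2}\le\Gamma$ at $\eta_0$.

We prove $\W^{1/2}\le\Gamma$ successively at $\eta=2^{-n}\eta_0$. Suppose it holds at the earlier points. Halving $\eta$ at most doubles $\|G\e_x\|$, so $\W^{1/2}\le2\Gamma$ on $[\eta,\eta_0]$. Thus \eqref{small} holds with $\theta=\eta_0$.

Fix a root $o$ and switch all boundary edges of $B_\ell(o)$. If the switching is admissible, Lemma \ref{pert} gives
$$
\|Gq_i\|\le\|\tilde G\tilde q_{i'}\|+C_\ell\,\eta_0^{1/4}\,\Gamma .
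$$
Suppose that at most $k$ of the edges $i'$ have, in $\tilde\G$, an endpoint that violates \eqref{typ}. For these we use $\|Gq_i\|\le C\Gamma$ and $|c_i|\le C\vartheta^{\ell/4}$. For the others we use the last display. Then \eqref{expand} yields
$$
\|G\e_o\|\le\|\phi\|+\sum_i|c_i|\,\|Gq_i\|\le C_\ell+\big(Ck\vartheta^{\ell/4}+C_\ell\,\eta_0^{\delta/4}\big)\Gamma\le\Gamma .
$$

The lift $\tilde\G$ has law $\P_R$ and is independent of the chosen tails. So the probability that more than $k$ of the edges $i'$ have such an endpoint is $O(N^{-D-2})$. Given $\G$, the switching is admissible with probability at least $1/2$. Hence the probability that the bound holds at the earlier points and fails at $o$ is $O(N^{-D-2})$. We sum over $o$ and $n$.
\end{proof}

\subsection{The Self-Consistent Equation}

Let $|z-E|\le2\kappa_0$ and let $\eta\le N^{-1/30}$ be at least a fixed multiple of $N^{-2/3}$. We call $z$ \emph{controlled} if w.o.p.
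$$
\W\preceq\Psi^{-1},\qquad\Theta\preceq\Psi,
$$
and the left side of \eqref{close} is at most $C\theta^{1/4}$ for $\max(\eta,N^{-1/10})\le\theta\le\kappa_0$. Throughout this subsection $z$ is controlled. Then w.o.p. the entries of $G$ are bounded, \eqref{small} holds for any fixed $\theta$ once $R$ is large, and
$$
\W/N\preceq h:=\frac1{N\Psi}=O(\Psi^2).
$$

We write $\av\cdot$ for the average over the sampled edges. For a single switching, it also includes the average over the edge $i$ of a given type. Switchings that are not admissible contribute $O(1/N)$ to the average of a bounded quantity.

\begin{lemma}\label{L2}
There is a constant $\ell$ such that $d_o=\|\Er|_{B_{\ell+1}(o)}\|$ satisfies $\frac1N\sum_od_o^2\preceq\Psi^2$ w.o.p. In particular, $\av{\|\Er\|^2}\preceq\Psi^2$ for a single switching.
\end{lemma}

\begin{proof}
Let $A_1=\frac1N\sum_od_o^2$ and $A_0=\frac1N\sum_j|\ve_{jj}|^2$. Let $U=N^{C\delta}\Psi^2$ be an upper bound for $\max_e|\rho_e|^2+\W/N$. Switch all boundary edges of $B_\ell(o)$. By Lemma \ref{pert}, for boundary edges $i$ and $k$,
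$$
|\tilde\ve_{ik}-\ve_{i'k'}|\le C_\ell\|\Er\|^2 .
$$
The $\ve_{i'i'}$ are independent, with means $\rho_i$ and second moments at most $A_0$. For $i\ne k$ we have $\av{|\ve_{i'k'}|^2}\le CU$. By \eqref{small},
$$
\av{\|\Er\|^4}\le C_\ell\,\theta^{1/2}\av{\|\Er\|^2}\le C_\ell\,\theta^{1/2}(d_o^2+A_1+U).
$$

We apply \eqref{expand} in $\tilde\G$, where the terms $L\phi$ contribute $O(1/N)$. For $j_-=o$ this gives
\begin{align*}
\av{\tilde d_o^{\,2}}&\le C_\ell\big(A_0+U+\theta^{1/2}(d_o^2+A_1)\big),\\
\av{|\tilde\ve_{jj}|^2}&\le C\vartheta^\ell A_0+C_\ell\big(U+\theta^{1/2}(d_o^2+A_1)\big).
\end{align*}
Set $Z_o=\sum_{j_-=o}|\ve_{jj}|^2+\mu d_o^2$ and $Z=\frac1N\sum_oZ_o=A_0+\mu A_1$. We choose $\ell$ large, then $\mu$ small, then $\theta$ small, and obtain
$$
\frac1N\sum_o\av{\tilde Z_o}\le\frac12Z+CU .
$$

The quantity $Z^{1/2}$ is a norm of the collection of local errors. A switching alters boundedly many balls, and on the other balls we use \eqref{incr}. So $Z^{1/2}$ changes by $O(U^{1/2})$, and $Z_+=Z+N^\delta U$ changes by a factor $1+o(1)$. Since switchings preserve $\P_R$,
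$$
\E[ZZ_+^p]=\frac1N\sum_o\E\av{\tilde Z_o\tilde Z_+^p}\le\E\big[(\tfrac23Z+CU)Z_+^p\big]+O(N^{-D}).
$$
Therefore $\E Z_+^{p+1}=O(N^\delta U\,\E Z_+^p)$ for every $p$, and Markov's inequality gives the claim.
\end{proof}

We call $(i,j)$ a \emph{cross pair} if $j=\bar i$, or if $j\ne i$ has the same tail as $i$. The sum of the vectors $q_{i'}$ over one type is constant on fibers, so
\begin{equation}\label{mean0}
\sum_{i'\text{ of type }e}Gq_{i'}=0 .
\end{equation}

\begin{lemma}\label{cross}
W.o.p. $\xi_e\preceq\Psi^{3/2}$ and $|\rho_e-\pi_e\Delta|\le Ct\max_f|\rho_f|+N^{C\delta}\Psi^{3/2}$.
\end{lemma}

\begin{proof}
Let $\chi$ be the average of $\ve_{ij}$ over the $N$ cross pairs of given types. A single switching of $i$ gives $\tilde\ve_{ij}=\ve_{i'j}+O(\|\Er\|^2)$, and $\av{\ve_{i'j}}=O(1/N)$ by \eqref{mean0}. For any function $F$ of the lift we have
$$
\E[\chi F]=\E\av{\tilde\ve_{ij}\tilde F}=\E[\av{\tilde\ve_{ij}}F]+\E\av{\tilde\ve_{ij}(\tilde F-F)} .
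$$
By Lemma \ref{L2}, $\av{\tilde\ve_{ij}}\preceq\Psi^2$ and $\av{|\tilde\ve_{ij}|}\preceq\Psi$. By \eqref{incr}, $\tilde\chi-\chi\preceq\Psi^2$. Taking $F=\bar\chi|\chi|^{2p-2}$ and using Young's inequality gives $\E|\chi|^{2p}=O\big((N^{C\delta}\Psi^{3/2})^{2p}\big)$, with $C$ independent of $p$. So $\chi\preceq\Psi^{3/2}$ w.o.p. This includes the bound on $\xi_e$.

Now insert \eqref{rec} on both sides of $\Er$ and average. Up to cross terms and $O(1/N)$, we get
$$
\rho=B(z)\rho,\qquad\Delta=\sum_fM_{f_-}(z)^2\rho_f .
$$
The coefficients differ from their values at $E$ by at most $Ct$. The claim follows from the first part of Lemma \ref{tree}.
\end{proof}

Let $K_e=\sum q_iq_i^T$ and $J_e=\sum q_iq_{\bar i}^T$, with sums over the edges of type $e$. Set $\tau(K,K')=N^{-2}\Tr(GKGK')$ and
$$
P=\Delta\big(\Delta-2\gamma\sqrt{z-E}\big).
$$
For a single switching, let $\mathcal O$ be the norm of the block of $\Er$ between the endpoints of $i$ and those of $i'$.

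\begin{lemma}\label{quad}
There is a random variable $\mathcal R$ with $\mathcal R\preceq\Psi^{5/2}+t\Psi^2+\av{\mathcal O^3}$ w.o.p. such that, for every function $F$ of the lift,
\begin{equation}\label{master}
\E[(P+\mathcal R)F]=-2\gamma\sum_e\omega_e\,\E\Big[\nu_e\big(\tau(K_{\bar e},K_e)+\tau(J_e,J_e^T)\big)F+\av{\tilde\ve_{i\bar i}(\tilde F-F)}\Big],
\end{equation}
where $i$ has type $e$. Moreover, w.o.p.
\begin{equation}\label{Pbound}
P\preceq t\Psi\big(\Psi^{1/2}+(N\eta t)^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\E[\xi_eF]=\E\av{\tilde\ve_{i\bar i}\tilde F}$. By \eqref{Et} and \eqref{tform},
\begin{align*}
\tilde\ve_{i\bar i}=\ve_{i'\bar i}&-\nu_e(\ve_{i'i}-\ve_{i'i'})(\ve_{\bar i\bar i}-\ve_{\bar i'\bar i})-\nu_e(\ve_{i'\bar i}-\ve_{i'\bar i'})(\ve_{i\bar i}-\ve_{i'\bar i})\\
&+O\big(\|\Er q_{i'}\|\,\|\Er\|\,\|\Er q_{\bar i}\|\big),
\end{align*}
where $\Er$ is restricted to the four endpoints. With $d=d_{i_-}$ and $d'=d_{i'_-}$, the remainder is $O\big((d+\mathcal O)(d'+\mathcal O)(d+d'+\mathcal O)\big)$. The variables $d$ and $d'$ are independent, and the mean of $\mathcal O^2$ given either edge is $\preceq h$. By Lemma \ref{L2}, the remainder has average $\preceq\Psi^3+\av{\mathcal O^3}$.

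By \eqref{mean0}, the terms with exactly one factor that connects $i$ and $i'$ average to $O(1/N)$. The other terms give
$$
\nu_e\big(\rho_e\rho_{\bar e}+\xi_e^2+\tau(K_{\bar e},K_e)+\tau(J_e,J_e^T)\big)+O(1/N).
$$
We multiply by $2\gamma\omega_e$ and sum over $e$. Then \eqref{exact}, Lemma \ref{cross} and the identity $2\gamma\sum_e\omega_e\nu_e\pi_e\pi_{\bar e}=1+O(t)$ give \eqref{master}.

For \eqref{Pbound} take $F=\bar P|P|^{2p-2}$. The traces $\tau$ and $\av{\mathcal O^3}$ are $\preceq h$, and $\av{|\tilde\ve_{i\bar i}|}\preceq\Psi$. By \eqref{incr} and $\Delta\preceq t$ we have $\tilde P-P\preceq th$. Young's and Markov's inequalities give
$$
P\preceq\Psi^{5/2}+t\Psi^2+h+(t\Psi h)^{1/2}\qquad\text{w.o.p.}
$$
Since $\Psi\le t$ and $h=O(\Psi^2)$, this is \eqref{Pbound}.
\end{proof}

\subsection{Proof of Theorem \ref{local}}

Fix $\kappa\in[0,\kappa_0]$. We show that w.o.p., along the vertical segment in $\D$,
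\begin{equation}\label{goal}
\Theta\le N^{-\delta/2}\Psi\qquad\text{and}\qquad\W\le C\eta^{-1/2-\delta}.
\end{equation}
For $\eta\ge N^{-1/30}$, Lemma \ref{init} gives the first bound and the hypothesis of Lemma \ref{rows}, which gives the second.

Suppose that \eqref{goal} and that hypothesis hold down to some $\eta_1\le N^{-1/30}$. Let $\eta_1N^{-\delta/240}\le\eta\le\eta_1$. At $\eta_1$ we have $|\im m|\le C\sqrt{\eta_1}$, so by monotonicity
$$
\frac1N\sum_x\|G\e_x\|^2\le CN^{\delta/120}\eta^{-1/2}.
$$
Since $\eta^{\delta/2}\le N^{-\delta/60}$, the fraction of vertices that violate \eqref{typ} is $O(N^{-\delta/120})$. Lemma \ref{rows} extends the bound on $\W$ to the new range. Then \eqref{close} with $\theta=\eta_1$ gives $\Theta\le N^{3\delta}\Psi$ there. So all points of the new range are controlled, with constants that do not depend on the step.

On $\D$ we have $N\eta t\ge cN^{\epsilon/2}$, and in the new range $\Psi^{1/2}\le N^{-1/120}$. If $C_1$ is large and $\delta$ is small, \eqref{Pbound} gives $|P|\le N^{-\delta}t\Psi$. Hence at each point either $|\Delta|\le N^{-\delta}\Psi/\gamma$ or $|\Delta|\ge\gamma t$. The first alternative holds at $\eta_1$, so by continuity it holds on the whole range. As $\kappa_0$ is small, Lemma \ref{cross} now gives the first bound in \eqref{goal}. A bounded number of such steps exhausts the segment. \qed

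\subsection{Proof of Theorem \ref{loop}}

In this subsection the constants in $\preceq$ may depend on $p$. Let $z$ be microscopic and let $z_*=E+\ii N^{-2/3+\epsilon}\in\D$. By the resolvent identity,
$$
\|G(z)\e_x\|\preceq\|G(z_*)\e_x\|,\qquad G(z)_{xy}-G(z_*)_{xy}\preceq N^{-1/3}.
$$
So \eqref{goal} shows that $z$ is controlled. We have $t,\Psi\preceq N^{-1/3}$ and $s\preceq1$. By \eqref{incr}, a switching changes each $s_j$, and hence $F$ and its first derivatives, by $\preceq N^{-1/3}$. We write $X\approx Y$ if $X-Y\preceq N^{-1}$.

Let $z'$ be microscopic for an edge $E'$ that is equal or unrelated to $E$, and let $G'$, $q'_i$, $\nu'_e$ be evaluated at $z'$. We extend our notation by setting $K_e=\sum q_i{q'_i}^T$, $J_e=\sum q_i{q'_{\bar i}}^T$ and $\tau(K,K')=N^{-2}\Tr(GKG'K')$. A matrix is \emph{local} if it is a linear combination, with bounded coefficients, of the projections onto fibers and the matrices $\sum\e_{i_-}\e_{i_+}^T$, summed over one type.

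\begin{lemma}\label{two}
Let $K'$ be local, and let $\Phi$ be $F$ or one of its first derivatives. Then $\E[\tau(J_e,K')\Phi]\approx0$, and
$$
\E[\tau(K_e,K')\Phi]\approx1_{E'=E}\;\pi_e\,\E[\tau(I,K')\Phi].
$$
The same holds for the second argument of $\tau$, with $K_e^T$ and $J_e^T$.
\end{lemma}

\begin{proof}
Let $J=\sum q_i{q'_j}^T$, summed over the cross pairs of given types. Then $\tau(J,K')$ is the average over these pairs of $N^{-1}(G'q'_j)^TK'Gq_i$, which is $\preceq N^{-2/3}$. We switch $i$. By \eqref{Gt}, this quantity becomes $N^{-1}(G'q'_j)^TK'Gq_{i'}$, up to two errors. The first is $\preceq N^{-2/3}(\|\Er(z)\|+\|\Er(z')\|)$. The second is $O(1/N)$ and comes from the boundedly many entries of $K'$ that change. The main term averages to zero by \eqref{mean0}. Lemma \ref{L2} and $\tilde\Phi-\Phi\preceq N^{-1/3}$ give $\E[\tau(J,K')\Phi]\approx0$.

Now insert \eqref{rec} next to $G$ and $G'$. Terms that contain $L$ are $O(1/N)$, because $GL=\Pi$ and the entries of both resolvents are bounded. The cross terms have just been shown to be negligible. So $\tau_e=\E[\tau(K_e,K')\Phi]$ satisfies
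$$
\tau_e\approx\zeta_e(E)\zeta_e(E')\sum_{e\to f}\tau_f,\qquad\E[\tau(I,K')\Phi]\approx\sum_fM_{f_-}(E)M_{f_-}(E')\,\tau_f .
$$
For unrelated edges the first relation gives $\tau_e\approx0$. For $E'=E$ we use the first part of Lemma \ref{tree}. The last claim follows by transposition.
\end{proof}

We now evaluate the terms of \eqref{master}. For the remainder, use \eqref{close} with $\theta=N^{-1/10}$. Each entry of $G$ is either $O(N^{-1/40})$ or at most twice the corresponding entry of $G(z^\theta)$ in absolute value. Since the entries are bounded,
$$
\av{\mathcal O^3}=O\big(N^{-1/40}\W/N+N^{-1}\theta^{-2}\big),\qquad\text{so}\qquad\mathcal R\preceq N^{-2/3-1/40}.
$$
By Lemma \ref{two}, applied in both arguments, the two traces in \eqref{master} may be replaced by $\pi_e\pi_{\bar e}N^{-2}\Tr G^2$.

For the last term we regard $F$ as a function of finitely many values $m(z')$, with conjugate points included. Let $u',v'$ be the vectors of \eqref{tform} at $z'$. By \eqref{Gt},
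$$
\tilde m(z')-m(z')=-\frac{2\nu'_e}N\,u'^TG'^2v'+O\big(\|\Er(z')\|\,\W(z')/N\big).
$$
We also have $\tilde\ve_{i\bar i}=\ve_{i'\bar i}+O(\|\Er\|^2)$. We expand $\tilde F-F$ to first order. By Lemma \ref{L2}, all remainders in $\av{\tilde\ve_{i\bar i}(\tilde F-F)}$ are $\preceq N^{-1}$. The two terms of $u'^TG'^2v'$ that depend on only one of $i,i'$ drop out by \eqref{mean0}. What is left is
$$
\sum_{z'}\frac{2\nu'_e}{N^3}\Big(\Tr\big(GK_{\bar e}G'^2K_e^T\big)+\Tr\big(GJ_{\bar e}G'^2J_e^T\big)\Big)\frac{\partial F}{\partial m(z')} .
$$

Lemma \ref{two} remains true with $q_i$ and $q'_i$ evaluated at $E$ and $E'$, since this changes $\tau$ by $\preceq N^{-1}$. Its two sides are then holomorphic in $z'$, so Cauchy's formula gives the version with $G'^2$. Hence the bracket may be replaced by $1_{E'=E}\,\pi_e\pi_{\bar e}\Tr(GG'^2)$, at a cost $\preceq N^{-1}$ in the expectation of the sum.

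We use $2\gamma\sum_e\omega_e\nu_e\pi_e\pi_{\bar e}=1+O(t)$ once more, together with $P\approx(m-m_0(E))^2-\gamma^2(z-E)$. Then \eqref{master} becomes
$$
\E\Big[\Big((m-m_0(E))^2-\gamma^2(z-E)+\frac{\Tr G^2}{N^2}\Big)F+\frac2{N^3}\sum_{z':E'=E}\Tr(GG'^2)\frac{\partial F}{\partial m(z')}\Big]\preceq N^{-2/3-1/40}.
$$
Dividing by $\gamma^{4/3}N^{-2/3}$ and taking $\delta$ small proves the theorem. \qed

\section{General Lifts}

We first extract bounds with no loss from the loop equations.

\begin{lemma}\label{mom}
Fix $p$, and let $\delta$ be small and $R$ large. Under $\P_R$, uniformly in $0\le x\le N^{3\epsilon/2}$,
$$
\E|s(\ii)|^{2p}=O(1),\qquad\E\big(\im s(x+\ii)\big)^{2p}=O\big((1+x)^{-p}\big).
$$
\end{lemma}

\begin{proof}
Let $w=x+\ii$, $Q=s(w)^2-w$ and $y=\im s(w)$. One of the numbers $|s\pm\sqrt x|$ is at least $(|s|^2+x)^{1/2}$, and the other is at least $y$. Therefore
$$
y\,(|s|^2+x)^{1/2}\le1+|Q| .
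$$
In particular $y|s|\le1+|Q|$ and $y^2\le1+|Q|$. Each of $|s'(w)|$, $|\Xi(w,w)|$ and $|\Xi(w,\bar w)|$ is at most $y$. Theorem \ref{loop} with $F=\bar Q|Q|^{2p-2}$ gives
$$
\E|Q|^{2p}=O\big(1+\E[y|Q|^{2p-1}+y|s||Q|^{2p-2}]\big)=O\big(\E(1+|Q|)^{2p-1/2}\big).
$$
So $\E|Q|^{2p}=O(1)$, and both claims follow.
\end{proof}

\begin{lemma}\label{couple}
Let $R$ be large and use the coupling of Lemma \ref{plant}. With probability $1-o(1)$, the functions $m$ of $\G$ and $\G_0$ differ by at most $N^{-1/2}$ at all microscopic $z$ and at all $z\in\D$ with $\eta=(\gamma N)^{-2/3}$.
\end{lemma}

\begin{proof}
We may assume that $\K$ has bounded size. Let $S$ consist of the balls of radius one in $\G_0$ around the vertices of $\K$. Planting turns the associated forest $\T$ into a graph $\tilde\T$ whose components are copies of $T$ or covers of $\B$ with exactly one cycle.

On a component with a cycle, $G_{\tilde\T}(x,y)$ is the sum of $G_T(\hat x,\hat y)$ over all lifts $\hat y$ of $y$, for a fixed lift $\hat x$ of $x$. Indeed, this series converges geometrically and uniformly in $z$ by Lemma \ref{tree}. It solves the finite system on the cycle that remains after the hanging trees are eliminated, and this system is invertible for $\eta\ne0$. So $\A$ and $\sft$ are bounded.

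By Theorem \ref{local}, the bound \eqref{close} holds in $\G_0$ for every fixed $\theta$ and all the points $z$ in question. The balls of any fixed radius around $S$ are disjoint trees. The argument for \eqref{small} therefore shows that $\|\Er\|\to0$ in probability, uniformly in $z$. The proof of \eqref{Gt} applies without change, and it shows that $m$ changes by $O(\W/N)\preceq N^{-2/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part $i)$ is proved in Appendix \ref{app}. Consider finitely many pairwise unrelated regular edges, or a single edge. A Nevanlinna function satisfies $|s(w)|\le C_w|s(\ii)|$, with $C_w$ locally bounded. By Lemmas \ref{mom} and \ref{couple}, the functions $s_E$ are therefore tight for locally uniform convergence, under the unconditioned law.

Take a subsequence along which they converge jointly. Their representing measures then converge vaguely, so the limiting measures are sums of unit masses. By Lemma \ref{couple}, the limit is the same under $\P_R$ for every large $R$. Given $p$, we can thus choose $\delta$ and $R$ and pass to the limit in Lemma \ref{mom} and Theorem \ref{loop}. The limit has all moments and satisfies the equations of Theorem \ref{BH}. So the rescaled eigenvalues converge vaguely to the Airy$_1$ process.

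By Theorem \ref{loop}, the equations at one edge persist when the law is reweighted by a smooth nonnegative function, with bounded derivatives, of finitely many values of $s$ at the other edges. Theorem \ref{BH} applies to the reweighted law as well. This proves the independence in $iii)$.

It remains to exclude eigenvalues far to the right of $E$. A rescaled eigenvalue within distance one of $x$ forces $\im s(x+\ii)\ge1/2$. We show that, under $\P_R$ and with probability at least $1-O(1/x_0)-o(1)$,
$$
\im s(x+\ii)\le\tfrac14\qquad\text{for all integers }x_0\le x\le\kappa_0(\gamma N)^{2/3}.
$$
For $x\le N^{3\epsilon/2}$ this follows from Lemma \ref{mom} with $p=2$ and a union bound. For larger $x$, Theorem \ref{local} gives $\im s(x+\ii)\le Cx^{-1/2}+CN^{-\delta/2}$. Lemma \ref{couple} transfers the bound to the unconditioned law, with $1/3$ in place of $1/4$.

So $(\gamma N)^{2/3}(\lambda_1-E)$ is tight from above, and vague convergence gives convergence of the ordered points. The statement about eigenvalues above $E+\kappa_0$ is Theorem \ref{BC}, since the limiting operator there is a direct sum of copies of $H_T$.
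\end{proof}

\begin{proof}[Proof of Corollary \ref{ram}]
The extreme points of $\spec H_T$ are $\pm E$ with $E=\|H_T\|$. If $\B$ is bipartite, the new spectrum is symmetric, and Theorem \ref{main} gives the limit $F_1(0)$.

In general $\zeta_e(-E)=-\zeta_e(E)$, so the two edges are unrelated unless $-1$ is an eigenvalue of $B(E)$. This matrix has spectral radius one. By the Perron-Frobenius theorem, the eigenvalue $-1$ would force all cycles of $\B$ to have even length. So if $\B$ is not bipartite, the limits are independent and the probability tends to $F_1(0)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sparse}]
By Appendix \ref{app}, $E_\pm=\sqrt{d_1-1}\pm\sqrt{d_2-1}$ are regular edges of the adjacency operator, and the limit of $AA^*$ has spectrum $[E_-^2,E_+^2]$. By Theorem \ref{BC}, the extreme new eigenvalues of $AA^*$ are asymptotically no further out than $E_\pm^2$. Their square roots are new eigenvalues of $H$. Theorem \ref{main} gives the claim with $c_\pm=d_1d_2\gamma_\pm^{2/3}/(2E_\pm)$, where $\gamma_\pm$ is the constant of the edge $E_\pm$.

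Let $B_0=(1_{e\to f})_{e,f}$, which has spectral radius $\mu=\sqrt{(d_1-1)(d_2-1)}$. We have $r_e(E_\pm)=\pm1/\mu$, and $\zeta_e\zeta_f=r_e$ whenever $e\to f$. So the square of the matrix $(\zeta_e(E_+)\zeta_e(E_-)1_{e\to f})$ is $-B_0^2/\mu^2$. If the edges are not unrelated, then $\pm\ii\mu$ is an eigenvalue of $B_0$, and all cycle lengths of $\B$ are divisible by four.
\end{proof}

\appendix
\section{Computing the Green Function of the Tree}\label{app}

The recursions and the square root behavior below are classical for periodic trees; see \cite{NW}. The parametrization by $r_e$ is the one underlying the Bethe formula of \cite{BBGSS}. We include the proofs because we need the constants.

\medskip\noindent{\it Identities.} Schur's formula gives the product formula for $G_T$ and
\begin{equation}\label{schur}
\frac{a_e^2}{\Sigma_e}+\sum_{e\to f}\Sigma_f=z-b_{e_+},\qquad\frac1{M_v}=z-b_v-\sum_{f_-=v}\Sigma_f .
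\end{equation}
Parts 3 and 4 of Lemma \ref{tree} follow by substitution. We also obtain $M_{e_+}=\nu_e\zeta_e$, and hence
$$
a_e^2M_{e_-}M_{e_+}=\frac{r_e}{(1-r_e)^2},\qquad(z-b_v)M_v=1+\sum_{e_-=v}\frac{r_e}{1-r_e}.
$$
The $z$-derivatives of these two relations are the off-diagonal and the diagonal entries of \eqref{ident}, with
$$
\Lambda_{xx}=\sqrt{z-E}\,\frac{M_x'}{2M_x},\qquad\omega_e=-\sqrt{z-E}\,\frac{r_e'}{2r_e}\,\nu_e .
$$

\medskip\noindent{\it The matrix $B$.} Let the core of $\B$ be what remains after repeatedly deleting leaves. It has minimum degree two and is not a cycle. So the relation $e\to f$ is irreducible on its directed edges, and some edge has two successors. The remaining edges only add nilpotent blocks to a block triangular form.

For real $z$ in the gap, the rows of $G_T$ are square summable, so $B(z)$ has spectral radius less than one. Hence $B(E)$ has spectral radius $\mu\le1$. On the core it is diagonally similar to $\mu$ times a stochastic matrix $(p_{ef})$. Then $(\zeta_e^41_{e\to f})$ is similar to $\mu^2(p_{ef}^2)$, an irreducible matrix with some row sum below one and none above. Its spectral radius is less than one, which proves part 2 by continuity.

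At a regular edge write $\Sigma_e=\Sigma_e(E)-\gamma\pi_e\sqrt{z-E}+O(|z-E|)$. The first order of \eqref{schur} gives $\pi=B(E)\pi$ and $\sum_fM_{f_-}^2\pi_f=1$. So $\mu=1$, and part 1 follows from the Perron-Frobenius theorem.

\medskip\noindent{\it The constant.} Let $y=\Sigma(z)-\Sigma(E)$, and evaluate all coefficients at $E$. Then \eqref{schur} reads
$$
-\frac{y_e}{\zeta_e^2}+\sum_{e\to f}y_f+\frac{y_e^2}{\zeta_e^2\Sigma_e}+O(|y|^3)=z-E .
$$
Multiply by $M_{e_+}^2\pi_{\bar e}$ and sum over $e$. These weights add up to one. The linear terms cancel, because $e\to f$ is equivalent to $\bar f\to\bar e$, and so
$$
\sum_{e:\,e\to f}M_{e_+}^2\pi_{\bar e}=\frac{M_{f_-}^2\pi_{\bar f}}{\zeta_{\bar f}^2}=\nu_f^2\pi_{\bar f}=\frac{M_{f_+}^2\pi_{\bar f}}{\zeta_f^2}.
$$
We are left with
\begin{equation}\label{solv}
z-E=\sum_e\frac{\nu_e^2\pi_{\bar e}}{\Sigma_e}\,y_e^2+O(|y|^3).
\end{equation}
Thus $\gamma^2\sum_e\nu_e^2\pi_e^2\pi_{\bar e}/\Sigma_e=1$. Since $\omega_e(E)=\frac\gamma4\nu_e(\pi_e/\Sigma_e+\pi_{\bar e}/\Sigma_{\bar e})$, this is the last claim of Lemma \ref{tree}.

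\medskip\noindent{\it The extreme edges are regular.} Let $E=\max\spec H_T$. For $z>E$ all $\Sigma_e$ and $M_v$ are positive and decreasing, and \eqref{schur} gives $\Sigma_f<z-b_{f_-}$. So the $\Sigma_e$ have finite positive limits at $E$, and the bound above on $(\zeta_e^41_{e\to f})$ applies.

We have $1/M_{e_+}=a_e^2(1-r_e)/\Sigma_e$. If one $M_v$ were infinite at $E$, then by connectedness $r_e(E)=1$ for all $e$. The products of the $\zeta_e^4$ along a cycle and along its reversal would then multiply to one. This contradicts the bound on the spectral radius, so all $M_v(E)$ are finite.

The Jacobian of the first system in \eqref{schur} is $-\mathrm{diag}(\zeta_e^{-2})(1-B)$. If $\mu<1$, the implicit function theorem would continue every $M_v$ across $E$ as a real analytic function, and $E$ would not be in the spectrum. So $\mu=1$. The Jacobian has a one-dimensional kernel, spanned by a vector $\pi\ge0$ that is positive on the core. We normalize it as in Lemma \ref{tree}.

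The computation of \eqref{solv} identifies the cokernel, and it shows that the solutions near $(\Sigma(E),E)$ form an analytic curve
$$
y=\theta\pi+O(\theta^2),\qquad z-E=\theta^2\sum_e\frac{\nu_e^2\pi_e^2\pi_{\bar e}}{\Sigma_e}+O(\theta^3).
$$
The sum is positive. So $\theta$ is an analytic function of $\sqrt{z-E}$ with nonzero derivative, and $\gamma>0$ by monotonicity. Hence $E$ is regular. For the smallest point of the spectrum we apply this to $-H_T$.

\medskip\noindent{\it The biregular tree.} Here $r_e=r$ does not depend on $e$. If $e_+=v$ has degree $d$, then \eqref{schur} gives
$$
\zeta_e=\frac{1+(d-1)r}z,\qquad M_v=\frac{1+(d-1)r}{z(1-r)},\qquad z^2=\frac{(1+(d_1-1)r)(1+(d_2-1)r)}r .
$$
The relevant root satisfies $|r|\le((d_1-1)(d_2-1))^{-1/2}$. The critical points $r=\pm((d_1-1)(d_2-1))^{-1/2}$ of the last expression are nondegenerate and correspond to $z=E_\pm$. For $d_1>d_2$, the functions $\zeta_e$ and $M_v$ are finite and nonzero there, and all $\partial_rM_v$ are positive. So $E_\pm$ are regular edges. As $z\to0$ we have $1+(d_1-1)r=O(z^2)$. Thus $M_v$ has no pole at zero on the side of degree $d_1$, and the limit of $AA^*$ has spectrum $[E_-^2,E_+^2]$.

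\end{document}
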